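\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\cU{{\cal U}}
\def\im{\operatorname{Im}}
\def\adj{\operatorname{adj}}
\def\dist{\operatorname{dist}}
\newcommand{\BOX}{\rule{2mm}{2mm}}
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{definition}[lemma]{DEFINITION}
\newtheorem{question}[lemma]{QUESTION}
\numberwithin{equation}{section}

\begin{document}

\title{Fibered manifolds, dominating maps\\ and the Oka property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A Riemann surface receives a nonconstant holomorphic map from the plane
exactly when it is $\PP^1$, $\CC$, $\CC^*$ or an elliptic curve. Buzzard
and Lu \cite{BL2} studied families of such curves. They constructed
sections and dominating maps in the complement of a double section, and
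arrived at a classification \cite[theorem 1.7]{BL2}: a surface fibered by
nonhyperbolic curves is dominable by $\CC^2$ if and only if it contains a
Zariski dense entire curve, if and only if its orbifold base is not
hyperbolic.

In this paper the fibers may have any dimension. We first extend the
classification, with the Oka property as conclusion, to all fibrations in
which entire curves in the fibers can be continued along arcs in the base.
One would like to assume only that the general fiber is Oka. We then show
that this stronger statement is false, even for projective threefolds.

Recall that an $n$-dimensional complex manifold is {\em dominable} if some
holomorphic map from $\CC^n$ into it has rank $n$ somewhere. It is {\em
Oka} if every holomorphic map into it from a neighborhood of a compact
convex set in any $\CC^k$ is a uniform limit on that set of entire maps.
Connected Oka manifolds are dominable and contain dense entire curves
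\cite{F}.

Throughout, $f:X\to C$ is a surjective holomorphic map from a connected
manifold of dimension $d+1$ to a Riemann surface. For $s\in C$, let $m_s$
be the least multiplicity of a component of the fiber $X_s$.

\begin{definition}\label{def}
A spray chart is an open set $\cU\subset X$ on which $f$ is a submersion,
together with holomorphic maps $\sigma_1,\dots,\sigma_d:\cU\times\CC\to X$
such that $\sigma_j(x,0)=x$, $f(\sigma_j(x,t))=f(x)$, and the vectors
$\partial_t\sigma_j(x,0)$ form a basis of $\ker df_x$.

We call $f$ arcwise elliptic if there are a closed discrete set
$E\subset C$ and a nowhere dense closed analytic subset $\Sigma$ of
$f^{-1}(C\setminus E)$ whose complement
$X^\circ=f^{-1}(C\setminus E)\setminus\Sigma$ satisfies:
\begin{itemize}
\item[\rm (i)] $X^\circ\to C\setminus E$ is a $C^\infty$ fiber bundle with
connected fibers;
\item[\rm (ii)] each point of $C\setminus E$ has a neighborhood $V$ such
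that every smooth section of $X^\circ$ over a smooth compact arc in $V$
takes its values in a single spray chart.
\end{itemize}
\end{definition}

No condition is put on the fibers over $E$, and $f$ need not be proper.
Our first result generalizes the section theorem \cite[theorem 1.3]{BL2}.

\begin{theorem}\label{thm:section}
Let $f:X\to R$ be arcwise elliptic over a noncompact Riemann surface, with
$m_s=1$ for all $s$. Let $K\subset R$ be compact and holomorphically
convex, let $E'\subset R$ be closed and discrete, and let $\varphi$ be a
holomorphic section near $K\cup E'$. Then $\varphi$ is a uniform limit on
$K$ of holomorphic sections over $R$ that agree with $\varphi$ to a
prescribed finite order at each point of $E'$.
\end{theorem}

For the classification, put $A=\sum(1-1/m_s)s$ and
$\chi(C,A)=e(C)-\deg A$, as in \cite{BL2}. This is $-\infty$ if $A$ has
infinite support.

\begin{theorem}\label{thm:main}
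Let $f:X\to C$ be arcwise elliptic. Then the following are equivalent.
\begin{itemize}
\item[\rm (a)] $X$ is Oka.
\item[\rm (b)] $X$ is dominable by $\CC^{d+1}$.
\item[\rm (c)] Some entire curve in $X$ does not lie in a fiber.
\item[\rm (d)] $C$ is quasiprojective and $\chi(C,A)\ge0$.
\end{itemize}
\end{theorem}

The existence of a dense, or a Zariski dense, entire curve lies between
(a) and (c), so it too is equivalent to these conditions.

Two more terms are needed to say which fibrations qualify. A smooth
variety $F$ is {\em spanned by groups} if, for all $x$ in some nonempty
open set, $T_xF$ is spanned by the images of Lie algebras under morphisms
of varieties $(G,1)\to(F,x)$, with $G$ an algebraic group. The map $f$ is
{\em of algebraic type} if, outside a closed discrete subset of $C$, it is
the pullback of a smooth morphism ${\cal X}\to T$ of quasiprojective
varieties with connected fibers, under a holomorphic map $\mu$ from $C$ to
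a projective compactification of $T$. This covers algebraic fibrations,
and also complements of hypersurfaces in $C\times\PP^n$ with arbitrary
holomorphic coefficients.

\begin{theorem}\label{thm:examples}
The map $f$ is arcwise elliptic in each of these cases.
\begin{itemize}
\item[\rm (1)] Outside a closed discrete subset of $C$, it is a
holomorphic fiber bundle with connected Oka fiber.
\item[\rm (2)] Outside a closed discrete subset of $C$, it is a proper
submersion whose fibers are complex tori.
\item[\rm (3)] It is of algebraic type, and uncountably many fibers are
spanned by groups.
\end{itemize}
The varieties spanned by groups include homogeneous varieties, rationally
connected projective manifolds, complements of smooth hypersurfaces of
degree at most $n+1$ in $\PP^n$, and all dominable projective surfaces of
Kodaira dimension at most $0$ other than blowups of simple abelian
surfaces.
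\end{theorem}

Cases (1) and (2) contain all the surfaces of \cite[theorem 1.7]{BL2}. The
exception at the end of the last list cannot be removed.

\begin{theorem}\label{thm:counter}
There is a smooth projective threefold $X$ with a fibration
$f:X\to\PP^1$ such that $m_s=1$ for all $s$ and:
\begin{itemize}
\item[\rm (i)] all but finitely many fibers are abelian surfaces blown up
at one point, and so are Oka;
\item[\rm (ii)] $X$ is the blowup of a projective Oka threefold along a
smooth rational curve, and contains a dense entire curve;
\item[\rm (iii)] $X$ is not dominable by $\CC^3$, and so is not Oka.
\end{itemize}
\end{theorem}

In particular, neither dominability nor the Oka property is a birational
invariant of projective manifolds. Kusakabe \cite{Kus} found a non-Oka
blowup of $\CC^n$ along an infinite discrete set; I know of no earlier
compact example.

The closest earlier work is that of An, Du, Guo, Wang and Xie. Building on
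OpenAI's proof that K3 surfaces are Oka \cite{O}, they found a local
criterion for the Oka property \cite{A1}, which we use for
(d)$\Rightarrow$(a). With it they proved that rationally connected
manifolds and the hypersurface complements above are Oka. In \cite{A2}
they proved the equivalence of (a) and (d) for proper torus fibrations
that have a section. Alarc\'on and Forstneri\v c \cite{AF} proved
approximation theorems for curves in elliptic surfaces, and Du, Guo and
Xie \cite{DGX} proved them for liftings of curves through smooth
projective morphisms with rationally connected fibers. In
theorem~\ref{thm:main} there need be no section, no group law and no
rational curve in the fibers, and multiple fibers are allowed. The
gluing constructions of section 2 adapt those of \cite{AF,O,A1} to
sections.

Section 2 proves theorem~\ref{thm:section}, and section 3 deduces
theorem~\ref{thm:main} and proves theorem~\ref{thm:examples}. Section 4,
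which can be read separately, constructs the threefold of
theorem~\ref{thm:counter}. Section 5 contains remarks and a question.

\section{Sections of an arcwise elliptic fibration}

\subsection{Standard tools}

Let $p:Z\to R$ be a holomorphic submersion to a noncompact Riemann
surface. For $K\subset R$ compact and $Q$ a closed polydisc, a {\em section
over $K\times Q$} is a holomorphic map $\varphi$ from a neighborhood of
$K\times Q$ to $Z$ with $p(\varphi(z,q))=z$. We use three known facts.

\smallskip\noindent
{\em Tubes} \cite[lemma 5.10.4]{F}. Such a $\varphi$ is the center
$F(z,q,0)$ of a holomorphic family of sections $F(z,q,v)$, with $v$ in a
small polydisc, such that each $F(z,q,\cdot)$ is biholomorphic onto an open
subset of the fiber. We call $F$ a tube around $\varphi$.

\smallskip\noindent
{\em Mergelyan's theorem} \cite[theorem 3.8.1]{F}. Let $S$ be the union of
a smoothly bounded compact set $K$ and finitely many disjoint smooth arcs
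meeting $K$ at most at their ends. A smooth section over $S$ that is
holomorphic near $K$ is a uniform limit of sections holomorphic near $S$.
Finite jets at finitely many points of $K$ can be kept. (A Stein
neighborhood of the graph reduces both assertions to the case of
functions.)

\smallskip\noindent
{\em Gluing} \cite[proposition 5.9.2]{F}, \cite[section 2]{A1}. Let
$U_1,U_2\Subset R$ be open sets such that $U_1\setminus U_2$ and
$U_2\setminus U_1$ have disjoint closures. Let $F$ be a tube over
$\overline U_1\times Q$. Let $G_\nu(z,q,v)$ be holomorphic families of
sections over $U_2$ that converge to $F$ uniformly for $z\in U_1\cap U_2$,
$q$ near $Q$ and $v$ near $0$. Then for large $\nu$ there are holomorphic
maps $a_\nu(z,q)$ over $U_1$ and $b_\nu(z,q)$ over $U_2$, tending uniformly
to $0$, with
$$F(z,q,a_\nu)=G_\nu(z,q,b_\nu)\qquad (z\in U_1\cap U_2).$$
We may make $a_\nu$ vanish to a given order at finitely many points outside
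$\overline U_2$. Indeed, write $F^{-1}G_\nu=v+c_\nu$. The equation is then
$a-b=c_\nu(b)$, and it is solved by a contraction, using a bounded linear
solution of the Cousin problem for $U_1,U_2$. To get the zeros, divide the
Cousin data by a function having just these zeros and multiply the
solution by it.

\subsection{Substitution in a spray}

The next lemma is a version for sections of the substitution lemma of
\cite[section 3]{A1}. Let $\Omega\subset\CC$ be a simply connected domain
and $p:Z\to\Omega$ a submersion. Let $\cU\subset Z$ be open, and let
$\sigma_1,\dots,\sigma_d:\cU\times\CC\to Z$ be holomorphic and fiber
preserving, with $\sigma_i(\cdot,0)$ the identity. Let
$H:\Omega\times\CC^k\to Z$ be holomorphic with $p(H(z,u))=z$. For
$w=(u,a_1,\dots,a_d)$ put
\begin{equation}\label{eq:Phi}
\Phi_0(z,w)=H(z,u),\qquad \Phi_i(z,w)=\sigma_i(\Phi_{i-1}(z,w),a_i).
\end{equation}
Let $W\subset\CC^{k+d}$ be an open set such that
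$\Phi_0,\dots,\Phi_{d-1}$ map $\Omega\times W$ into $\cU$.

\begin{lemma}\label{lem:subst}
Let $K\subset L\subset\Omega$ be compact, with $K$ a closed Jordan domain.
If $w(z,q)$ is holomorphic near $K\times Q$ with values in $W$, then
$\Phi_d(z,w(z,q))$ is a uniform limit on $K\times Q$ of sections over
$L\times Q$.
\end{lemma}

\noindent{\bf Proof:} We prove this for each $\Phi_i$ by induction, for all
$K$, $L$ and $w$ at once. For $i=0$, approximate $u$ by polynomials.

For the inductive step, identify $\Omega$ topologically with a plane so
that $K$ is the closed unit disc and $L$ lies in a concentric open disc
$D$. In this model let $\gamma$ be a radial segment from $\partial K$ to a
point outside $\overline D$, and let $\delta$ be the distance to
$K\cup\gamma$. Extend $w$ along $\gamma$ so that it is independent of $z$
there. By Mergelyan's theorem, applied to Taylor coefficients in $q$, we
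may then assume that $w$ is a polynomial map taking $K'\times Q$ into $W$,
where $K'=\{\delta\le3\eta\}$ and $\eta$ is small.

The induction hypothesis gives a section $H'$ over
$(\overline D\cup K')\times Q$ that is close to $\Phi_{i-1}(z,w)$ on
$K'\times Q$. In particular $H'(K'\times Q)\subset\cU$. Let $F$ be a tube
around $H'$, thin enough to stay in $\cU$ over $K'\times Q$, and put
$$U_1=D\cap\{\delta>\eta\},\qquad U_2=D\cap\{\delta<2\eta\}.$$
The compact sets $K$ and $\overline{U_1\cap U_2}$ are disjoint, and their
union has connected complement because of the opening along $\gamma$. So
there are polynomials $P_\nu(z,q)$ tending to $a_i(z,q)$ over $K$ and to
$0$ over $\overline{U_1\cap U_2}$. The families
$G_\nu=\sigma_i(F,P_\nu)$ are defined over $U_2$ and tend to $F$ on the
overlap. Gluing yields sections over $L\times Q$ that tend to
$\sigma_i(H',a_i)$ on $K\times Q$, and this is as close as we like to
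$\Phi_i(z,w)$. $\BOX$

\subsection{A holomorphic section}

We return to $f:X\to R$. Holomorphic sections, and the maps $\sigma_j$ of a
spray chart, take their values where $f$ is a submersion, so the tools
above apply.

\begin{lemma}\label{lem:collar}
Let $K\subset R$ be compact with smooth boundary, and let
$\partial K\times[0,2]$ be an outer collar. Let $\lambda$ be a smooth
section over $K$ and the collar, holomorphic near $K$, that maps each
segment $I_\zeta=\{\zeta\}\times[0,2]$ into a spray chart. Then $\lambda$
is a uniform limit on $K$ of sections holomorphic near
$K\cup(\partial K\times[0,1])$, with the same finite jets at finitely many
given points of $K$.
\end{lemma}

\noindent{\bf Proof:} Fix a metric on $X$ and $\zeta\in\partial K$. Let
${\cal K}$ be a compact neighborhood of $\lambda(I_\zeta)$ in a spray chart
$\cU$. By the inverse function theorem there are a polydisc
$W\subset\CC^d$ and $\epsilon_\zeta>0$ with the following properties. For
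$x\in{\cal K}$ and $a\in W$, all the compositions
$\sigma_i(\cdots\sigma_1(x,a_1)\cdots,a_i)$ lie in $\cU$. Every $x'$ in the
fiber of $x$ within distance $3\epsilon_\zeta$ of $x$ is the full
composition for a unique $a\in W$, which is holomorphic in $(x,x')$.

Mergelyan's theorem gives a holomorphic section $h_\zeta$ on a simply
connected neighborhood $\Omega_\zeta$ of $I_\zeta$, with values in
${\cal K}$ and within $\epsilon_\zeta$ of $\lambda$. By compactness,
finitely many segments $I_{\zeta_j}$ cut the collar into closed rectangles,
each contained in one of finitely many $\Omega_\zeta$. Let $\epsilon$ be
the least of the corresponding $\epsilon_\zeta$.

Let $S=K\cup\bigcup I_{\zeta_j}$. Approximate $\lambda$ on $S$ by a
holomorphic section $\varphi$, and take a tube $F(z,v)$ around $\varphi$
that stays within $2\epsilon$ of $\lambda$ near $S$. Let $\delta$ be the
distance to $S$ in a product metric on the collar, and put
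$$D=K\cup(\partial K\times[0,3/2)),\quad U_1=D\cap\{\delta<2\eta\},\quad
U_2=D\cap\{\delta>\eta\}$$
for small $\eta$. The set $U_2$ has one component in each rectangle, and
the closure of its intersection with $U_1$ is a U-shaped Jordan domain. On
that domain $F$ is within $3\epsilon_\zeta$ of the relevant $h_\zeta$. So
it has the form $\Phi_d(z,w(z,v))$ of (\ref{eq:Phi}), with $H=h_\zeta$ and
$k=0$. Lemma~\ref{lem:subst}, with $v$ as the parameter, gives families
$G_\nu$ over $U_2$ that tend to $F$ on $U_1\cap U_2$. Gluing them to $F$
gives sections over $D$ that tend to $\varphi$ on $K$. Both approximations
can keep the given jets. $\BOX$

\medskip\noindent
{\bf Proof of theorem~\ref{thm:section}:} Since $m_s=1$, there is a local
section at every point of $R$, so we may assume $E\subset E'$. Exhaust $R$
by smoothly bounded holomorphically convex compact sets whose boundaries
miss $E'$. It suffices to treat a pair $K\Subset L$ of such sets, with $L$
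connected: given a section $\varphi$ near $K$, we must approximate it by
sections near $L$ with the prescribed jets on $E'\cap L$.

Add to $K$ small discs around the other points of $E'\cap L$, with the
given sections on them. If the result is empty, add any small disc with a
section. After a perturbation in a tube that keeps the jets, no component
is mapped into $\Sigma$. Then $\varphi^{-1}(\Sigma)$ is discrete outside
$E$, and this remains true for close approximations of $\varphi$.

Attach disjoint arcs to $K$ so that $L$ is obtained from a thin
neighborhood $K_1$ of the union by adding a collar. We may choose the ends
of the arcs where $\varphi$ lies in $X^\circ$. By (i) of
definition~\ref{def}, $\varphi$ extends smoothly along the arcs in
$X^\circ$. By Mergelyan's theorem we may therefore assume that $\varphi$ is
holomorphic near $K_1$.

The remaining collar contains no point of $E'$. Choose $h>0$ such that
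each of its segments of height $2h$ lies in one of the sets $V$ in (ii).
Suppose that the section has been constructed up to some level. After
lowering that level by less than $h/2$, it maps the level curves into
$X^\circ$. By (i) it continues smoothly in $X^\circ$ for a further height
$2h$, and by (ii) lemma~\ref{lem:collar} applies and gains the height $h$.
Finitely many such steps reach $\partial L$. $\BOX$

\section{Fibered manifolds}

\subsection{Proof of theorem~\ref{thm:main}}

We use the following result of An, Du, Guo, Wang and Xie
\cite[theorem 1.8]{A1}. Write $\Delta_r$ for the disc of radius $r$. An
$n$-dimensional manifold $X$ has the {\em local approximation property} at
$x$ if there are a neighborhood $V$ of $x$, radii $R_\nu\to\infty$ and
holomorphic maps
$$h_{j,\nu}:V\times\Delta_{R_\nu}\to X,\qquad h_{j,\nu}(y,0)=y,\qquad
1\le j\le n,$$
that converge locally uniformly on some $V\times\Delta_r$ to maps $h_j$
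whose derivatives $\partial_th_j(x,0)$ form a basis of $T_xX$.

\begin{theorem}[\cite{A1}]\label{thm:lap}
If $X$ has the local approximation property outside a set of zero
$(2n-1)$-dimensional Hausdorff measure, then $X$ is Oka.
\end{theorem}

This asks for a family of large discs in every direction. Transverse to the
fibers, however, a single entire curve is enough.

\begin{lemma}\label{lem:one}
Let $H:\CC\to X$ be holomorphic with $(f\circ H)'(0)\ne0$, and suppose that
$x=H(0)$ lies in a spray chart. Then $X$ has the local approximation
property at $x$.
\end{lemma}

\noindent{\bf Proof:} The map
$\Phi(u,a)=\sigma_d(\cdots\sigma_1(H(u),a_1)\cdots,a_d)$ is biholomorphic
from a small polydisc $W\subset\CC^{d+1}$ onto a neighborhood of $x$, and
its partial compositions stay in the chart. Let $Q=\frac12\overline W$, and
let $e_j$ be the coordinate vectors. Apply lemma~\ref{lem:subst} to the
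projection $\CC\times X\to\CC$, with $k=1$ and $w(t,q)=q+te_j$. It shows
that, for a small fixed $r$, the map $\Phi(q+te_j)$ is the uniform limit on
$\overline\Delta_r\times Q$ of maps $\varphi_{j,\nu}$ holomorphic near
$\overline\Delta_\nu\times Q$. For large $\nu$, the map
$\varphi_{j,\nu}(0,\cdot)$ has an inverse $\psi_{j,\nu}$ on a fixed
neighborhood of $x$, and $\psi_{j,\nu}\to\Phi^{-1}$. Take
$h_{j,\nu}(y,t)=\varphi_{j,\nu}(t,\psi_{j,\nu}(y))$. $\BOX$

\medskip
We now prove the theorem. The implications
(a)$\Rightarrow$(b)$\Rightarrow$(c) are clear. If $g$ is a curve as in (c),
then $f\circ g$ takes each value $s$ with multiplicity at least $m_s$. The
orbifold Ahlfors lemma \cite[section 4.1]{BL2} then gives (d).

Assume (d). There is a holomorphic map $r:\CC\to C$ that omits at most two
points and has local degree $m_{r(u)}$ at every $u$. Namely, we take the
orbifold uniformization of $(C,A)$, restricted to $\CC$ if its source is
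$\PP^1$. If $(C,A)$ is a sphere with one or two marked points, we instead
remove two points, including those, and take the exponential map. Note that
$r$ is unramified over $C\setminus E$.

Let $\tilde X$ be the smooth locus of the normalization of $X\times_C\CC$.
The map $\tilde X\to\CC$ is arcwise elliptic, with exceptional set
$r^{-1}(E)$. Near a general point of a component of $X_s$ of multiplicity
$m=m_s$, the fiber product has the equation $x_1^m=u^m$. Its normalization
consists of $m$ smooth sheets, each with a reduced fiber over $u=0$. So all
the least multiplicities of $\tilde X\to\CC$ are $1$.

By theorem~\ref{thm:section}, every $x\in X^\circ$ with $f(x)\in r(\CC)$
lies on an entire curve that lifts $r$. Since $x$ lies in a spray chart,
lemma~\ref{lem:one} gives the local approximation property at $x$. The
remaining points of $X$ lie in $\Sigma$ or in one of countably many fibers,
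so theorem~\ref{thm:lap} gives (a). $\BOX$

\subsection{Proof of theorem~\ref{thm:examples}}

In case (1), let $V\times F$ be a local trivialization. A section over an
arc has a contractible Stein neighborhood $\cU$, on which the vertical
tangent bundle has a holomorphic frame. The Oka principle with jet
interpolation \cite[theorem 5.4.4]{F}, for maps $\cU\times\CC\to F$, gives
sprays with these initial velocities. In case (2), a local frame of the
bundle of Lie algebras gives complete vertical vector fields, and we take
their flows. In both cases $\Sigma$ is empty.

In case (3), replace $T$ by the smooth locus of the Zariski closure of the
image of $\mu$. Then every proper subvariety of $T$ pulls back to a closed
discrete subset of $C$. Let $k\subset\CC$ be a countable algebraically
closed field over which ${\cal X}\to T$ is defined. We can choose a fiber
spanned by groups, and a point $x$ of it at which the spanning holds, such
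that $x$ lies on no proper $k$-subvariety of ${\cal X}$. Choose morphisms
$g_j$ from groups $G_j$ to this fiber, with $g_j(1)=x$, and vectors
$v_j\in\operatorname{Lie}G_j$ whose images form a basis of the tangent
space of the fiber.

These data are defined over a finitely generated extension of $k(x)$. So
they spread out to a family over a variety $M$ that dominates ${\cal X}$.
After cutting $M$ by hyperplanes and shrinking it, $M$ is a finite
unramified cover of a dense Zariski open set ${\cal X}^\circ$. After
shrinking $T$, the map ${\cal X}^\circ\to T$ is a $C^\infty$ fiber bundle
with connected fibers. The holomorphic maps
$$M\times\CC\to{\cal X},\qquad (y,t)\mapsto g_{j,y}(\exp(tv_j(y)))$$
are then multivalued sprays on ${\cal X}^\circ$. Let $X^\circ$ be the
pullback of ${\cal X}^\circ$. A section of $X^\circ$ over an arc has a
simply connected neighborhood, on which the sprays have single valued
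branches. This is the required chart.

It remains to check the list. Homogeneous varieties are clear. In a
rationally connected manifold, the very free rational curves through a
general point have an open set of tangent directions \cite[IV.3]{Kol}.
Rational surfaces, ruled surfaces over an elliptic curve, bielliptic
surfaces and nonsimple abelian surfaces have two transverse covering
families of curves of geometric genus at most one. So do projective K3
surfaces, by \cite[theorem A]{CG} as observed in \cite{O}, and hence
Enriques surfaces. This property is birational. Simple abelian surfaces are
homogeneous.

For a smooth hypersurface $\{P=0\}$ of degree $e$ with $2\le e\le n+1$, we
use polar equations, as in \cite{A1}. For a general point $x$, let $Y_x$ be
the scheme of $y\in\PP^n$ with $P(y+tx)\equiv0\bmod t^{e-1}$. It is defined
by $e-1\le n$ equations of degrees $e,\dots,2$. Fix $y\in Y_x$, and let
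$N\subset\CC[t]/(t^{e-1})$ be the image of $v\mapsto(\partial_vP)(y+tx)$.
By generic smoothness, each infinitesimal motion $w$ of $x$ is accompanied
by a motion $v$ of $y$, so that $(\partial_{v+tw}P)(y+tx)\equiv0$. Thus
$tN\subset N$. Since the hypersurface is smooth, $N$ contains a unit, and
so $N$ is everything. Hence $Y_x$ is a smooth complete intersection, and it
lies in no hyperplane. The lines from $x$ to $Y_x$ therefore span
$T_x\PP^n$, and each meets the hypersurface in at most two points. The case
$e=1$ is trivial. $\BOX$

\section{A threefold that is not dominable}

The main step is an estimate of Schottky type: in a general family of
abelian surfaces, a holomorphic family of very large discs in the fibers
must cross the zero section at an isolated point.

\subsection{Betti coordinates}

Let $\tau$ be a holomorphic map from a disc $U$ to the Siegel upper half
space of degree two, and put $Y=\im\tau$. Let ${\cal V}$ be the space of
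polynomials in the entries of $\tau$ spanned by
$1,\tau_{11},\tau_{12},\tau_{22},\det\tau$, that is, by the maximal minors
of $(I,\tau)$. Call $\tau$ {\em general} if $\det\tau'\not\equiv0$ and no
nonzero polynomial in the span of ${\cal V}\cdot{\cal V}$ vanishes
identically along $\tau$. This condition is preserved by
$Sp_4(\RR)$, by reparametrization and by analytic continuation.

Assume that $\tau$ is general, and fix a closed disc $U_0\subset U$.
Constants and exponents below depend only on $\tau$ and $U_0$. All discs
lie in $U_0$ and have radius at most $1/2$.

For a holomorphic map $x(z,t)$ to $\CC^2$, the Betti coordinates
$\beta=(a,b)\in\RR^4$ are defined by $x=a+\tau(z)b$. We call $x$ {\em flat}
if $\beta$ is constant. Put
$$\dot x=\partial_tx,\qquad \xi=\partial_zx-\tau'b,\qquad
\kappa=\tau'Y^{-1}/2i.$$
Differentiating $x=a+\tau b$ and $b=Y^{-1}\im x$ gives
\begin{equation}\label{eq:betti}
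da+\tau\,db=\xi\,dz+\dot x\,dt,\qquad
\partial_{\bar z}\xi=\kappa\bar\xi,\qquad
\partial_{\bar t}\xi=\kappa\overline{\dot x}.
\end{equation}
Subtracting a flat map from $x$ does not change $\xi$. We need two
elementary facts.

\smallskip\noindent
(F1) Let ${\cal H}$ be a set of nonzero real analytic functions on $U$ that
is compact in the $C^\infty$ topology. Then there is $m$ such that
$\sup_D|h|\ge r^m$ for all $h\in{\cal H}$ and all discs $D$ of radius $r$.
Indeed, by compactness some derivative of bounded order is bounded below at
each point, and Taylor's formula applies.

\smallskip\noindent
(F2) Let $Q(z,\zeta)$ be holomorphic in $z$ and antiholomorphic in $\zeta$,
with $|Q|\le1$ on $D\times D$. Then
$|Q|\le\sup_D|Q(z,z)|^\vartheta$ on $D'\times D'$, where $D'$ is the
concentric disc of radius $cr$ and $c,\vartheta>0$ are absolute. Indeed,
the diagonal is $\RR^2\subset\CC^2$ in suitable coordinates, and the two
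constants theorem applies in each variable.

\smallskip
We prove the next two lemmas by taking a sequence of counterexamples with
$m\to\infty$. Along it, a quantity is {\em moderate} if it is at most
$r^{-N}$ for some $N$. It is {\em negligible} if for every $N$ it is
eventually at most $r^N$.

\begin{lemma}\label{lem:A}
There is $m$ such that $\sup_D|\det(\ell,\kappa\bar\ell)|\ge r^m$ for every
disc $D$ of radius $r$ and every holomorphic $\ell:D\to\CC^2$ with
$1/2\le|\ell|\le4$.
\end{lemma}

\noindent{\bf Proof:} Write $\adj$ for the adjugate, which is linear on
$2\times2$ matrices. Put $n=\tau'\cdot(-\ell_2,\ell_1)^T$, and define
holomorphic maps to $\CC^4$ by $u=(\adj(\tau)n,-n)$ and
$v=(\ell,\adj(\tau)\ell)$. Since $Y^{-1}=\adj(\tau-\bar\tau)/(2i\det Y)$,
$$-4\det Y\cdot\det(\ell,\kappa\bar\ell)=\langle u,v\rangle
=\textstyle\sum u_j\bar v_j.$$
If this is negligible on $D$, then by (F2)
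$\langle u(z),v(\zeta)\rangle$ is negligible on $D'\times D'$.

The vector $v(z)$ lies in the graph $\Pi(z)$ of $\adj\tau(z)$. For a plane
$W\subset\CC^4$, let $h_W(z)$ be the determinant of an orthonormal basis of
$W$ and the standard basis of this graph. It comes from an element of
${\cal V}$, which is nonzero because every plane has a Lagrangian
complement. Also $\dist(v(z),W)\ge c|h_W(z)|$. The vector $u(z)$ lies in
the image of $\Pi(z)$ under a fixed unitary map, and
$|u|\ge c|\det\tau'|$. So (F1), applied to the functions $h_W\det\tau'$,
shows that on $D'$ both $u$ and $v$ reach distance $r^{N}$ from every
plane, for a fixed $N$.

We can therefore choose successively three values of $u$, and three values
of $v$, whose exterior products have norm at least $r^{3N}$. The two
three-dimensional spans have a unit vector $e$ in common, and its
coefficients in each triple are moderate. Then $\langle e,e\rangle$ is
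negligible, which is absurd. $\BOX$

\begin{lemma}\label{lem:B}
There is an integer $m\ge1$ with the following property. Let $x(z)$ be
holomorphic on the disc $D$ of center $z_0$ and radius $r$, with
$|\xi|\le8|\xi(z_0)|$. Then for every unit vector $k\in\RR^4$,
$$\sup_D|k\cdot(\beta-\beta(z_0))|\ge r^m|\xi(z_0)|.$$
\end{lemma}

\noindent{\bf Proof:} We may assume $|\xi(z_0)|=1$ and $\beta(z_0)=0$, so
that $x$ is bounded. The group $Sp_4(\RR)\cap O(4)$ is transitive on unit
vectors, so after a change of symplectic basis $k\cdot\beta=b_1$. This
multiplies $x$ and $\xi$ by a bounded matrix with bounded inverse, and
replaces $\tau$ by a member of a compact family of general maps.

Put $p=\tau_{22}$ and $s=\tau_{12}$. The functions $1,p,s,p^2,ps,s^2$ are
linearly independent, and
\begin{equation}\label{eq:b1}
b_1\det Y=\im p\,\im x_1-\im s\,\im x_2.
\end{equation}
Suppose that this is negligible. By (F2), so is
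$$(p(z)-\overline{p(\zeta)})(x_1(z)-\overline{x_1(\zeta)})
-(s(z)-\overline{s(\zeta)})(x_2(z)-\overline{x_2(\zeta)})$$
on $D'\times D'$. For fixed $\zeta$, this is
$(px_1-sx_2)-\overline{p(\zeta)}x_1+\overline{s(\zeta)}x_2$ plus a bounded
combination of $1,p,s$. By (F1) we can choose three points $\zeta\in D'$ at
which the matrix of values of $1,p,s$ has moderate inverse. Hence on $D'$
each of $x_1$, $x_2$ and $px_1-sx_2$ is a moderate combination of $1,p,s$,
up to a negligible error. Comparing the coefficients of $p^2,ps,s^2$ by
(F1), we get
$$x_1=e_1+cs,\qquad x_2=e_2+cp$$
up to negligible errors, with complex constants $e_1,e_2,c$.

Now (\ref{eq:b1}) shows that
$\im e_1\im p-\im e_2\im s+\im c\,\im(p\bar s)$ is negligible. The
functions $\im p$, $\im s$, $\im(p\bar s)$ are linearly independent, so by
(F1) the imaginary parts of $e_1,e_2,c$ are negligible. Thus $x$ differs on
$D'$ from a flat map by a negligible holomorphic map. By Cauchy's estimate
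$\xi(z_0)$ is negligible, a contradiction. $\BOX$

\subsection{A Schottky estimate}

\begin{prop}\label{prop:schottky}
There is an integer $\alpha\ge1$ with the following property. Let $x(z,t)$
be holomorphic on a bidisc of center $(z_0,0)$ and radius $\epsilon\le1/2$
over $U_0$. Suppose that for no $(a,b)\in\ZZ^4$ does the equation
$x(z,t)=a+\tau(z)b$ have an isolated solution. Then
$|\dot x(z_0,0)|\le\epsilon^{-\alpha}$.
\end{prop}

\noindent{\bf Proof:} Take a sequence of counterexamples with
$\alpha\to\infty$; the symbol $o(1)$ refers to this sequence. After halving
$\epsilon$, the maps are holomorphic on the closed bidiscs.

We twice use a selection in the manner of Zalcman's lemma. Let $g\ge0$ be
continuous on a closed polydisc of radius $\epsilon\le1/2$, with central
value $g_0\to\infty$ and $1/\epsilon=g_0^{o(1)}$. Define $N$ by
$\epsilon^Ng_0=1$, so that $N\to\infty$ and $N\le\log_2g_0$. Choose a point
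maximizing $\varrho^Ng$, where $\varrho$ is the distance to the boundary in
the maximum norm. The value $g_1$ there is at least $g_0$. The polydisc of
radius $\delta=\varrho/N$ about it satisfies $1/\delta=g_1^{o(1)}$, and
$g\le4g_1$ on it.

\smallskip\noindent
{\em Step 1: a section with large derivative.} Apply the selection to
$|\dot x|$, and shrink by a constant factor. We get $L\to\infty$ and a
bidisc of radius $\delta=L^{-o(1)}$ on which $L/2\le|\dot x|\le4L$. By
(F1), $|\det\tau'(z)|\ge L^{-o(1)}$ at some $z$ in the half disc. There
$|\partial_{\bar t}\xi|\ge L^{1-o(1)}$, by (\ref{eq:betti}). Since $\xi$ is
harmonic in $t$, we have $|\xi(z,t_1)|\ge L^{1-o(1)}$ for some $t_1$ in the
half disc.

Until step 4 we fix $t=t_1$. Apply the selection to $|\xi|$ on the disc of
radius $\delta/2$ about $z$. We get $M\to\infty$ and a disc $D$ of radius
$r=M^{-o(1)}$ on which $|\xi|\le4M$, with $|\xi|=M$ at the center. On $D$,
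the map $x$ differs from a flat map by $O(Mr)$. So by Cauchy's estimates,
after shrinking $D$ by a constant factor, $|\xi|\ge M/2$ on $D$, and for
each fixed $j\ge1$
\begin{equation}\label{eq:der}
|\nabla^j\beta|=O(Mr^{1-j}),\qquad |\nabla^j\xi|=O(Mr^{-j}),\qquad
|\nabla^j\dot x|=O(Lr^{-j}).
\end{equation}

\smallskip\noindent
{\em Step 2: transversality.} Put $\ell=\dot x/L$ and
$G=\det(\ell,\xi/M)$, and let $\gamma$ be the supremum of $|G|$ on the half
disc. There $\xi/M=c\ell+O(\gamma)$, with $|c|$ bounded below if $\gamma$
is small. By (\ref{eq:betti}),
$$\partial_{\bar z}G=\bar c\det(\ell,\kappa\bar\ell)+O(\gamma).$$
Since $\nabla^2G=O(r^{-2})$, the left side is $O(\gamma^{1/2}/r)$ on the
quarter disc. Lemma~\ref{lem:A} therefore gives $\gamma\ge M^{-o(1)}$. So
there is a disc $D_1\subset\frac34D$, of radius $M^{-o(1)}$ and center
$z_1$, on which
$$|G|\ge\eta=M^{-o(1)}.$$

\smallskip\noindent
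{\em Step 3: equidistribution.} Let $m$ be as in lemma~\ref{lem:B}. Apply
that lemma on the disc about $z_1$ whose radius is the smaller of the
radius of $D_1$ and a small multiple of $r^m$. By (\ref{eq:der}), the
Taylor remainder of order $m+1$ is at most half of the resulting lower
bound. So for each unit vector $k$, some directional derivative of
$k\cdot\beta$ of order $j\in[1,m]$ has size at least $M^{1-o(1)}$ at $z_1$,
uniformly in $k$. By (\ref{eq:der}) this remains true on a disc
$D_2\subset D_1$ of radius $M^{-o(1)}$ that is independent of $k$.

Integrate along chords in that direction. For $j\ge2$ use van der Corput's
lemma \cite[VIII.1.2]{St}, and for $j=1$ integrate by parts, using
(\ref{eq:der}). We obtain
$$\Big|\frac1{|D_2|}\int_{D_2}e^{2\pi i\,k\cdot\beta}\Big|\le
M^{-1/m+o(1)}\qquad\mbox{uniformly in }k\in\ZZ^4\setminus\{0\}.$$
Put $\rho=M^{-1/(5m)}$. There is a smooth function on $\RR^4/\ZZ^4$ of mean
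$1$, supported in the ball of radius $\rho$ about $0$, whose Fourier
coefficients have absolute sum $O(\rho^{-4})$. The average over $D_2$ of
its composition with $\beta$ is $1+o(1)$. So there are $z_2\in D_2$ and
$(a,b)\in\ZZ^4$ with $|\beta(z_2)-(a,b)|\le\rho$.

\smallskip\noindent
{\em Step 4: an isolated solution.} On the unit bidisc put
$$\Psi(u,v)=x(z_2+u/M,\,t_1+v/L)-a-\tau(z_2+u/M)\,b.$$
This is defined because $1/M=o(r)$ and $1/L=o(\delta)$. It is bounded,
because $|\nabla\beta|=O(M)$ for $t=t_1$ and $|\dot x|\le4L$. At the origin,
$\Psi=O(\rho)$, $\partial_u\Psi=\xi/M+O(\rho/M)$ and $\partial_v\Psi=\ell$,
so the Jacobian has modulus at least $\eta/2$. By the inverse function
theorem, $\Psi$ maps a neighborhood of $0$ biholomorphically onto a ball of
radius $c\eta^2$ about $\Psi(0)$. Since $\rho=o(\eta^2)$, this ball
contains $0$. So $\Psi$ has an isolated zero, contrary to the hypothesis.
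$\BOX$

\subsection{Construction of the threefold}

By Igusa's theorem \cite{I}, the Satake compactification of the moduli
space ${\cal A}_2$ of principally polarized abelian surfaces is the
weighted projective space $\PP(2,3,5,6)$. Its boundary is a curve. Take a
general point $\tau^0$ of the Siegel space and consider the germ
$$(\tau_{11},\tau_{12},\tau_{22})=\tau^0+(z,z^5,z^{25}).$$
Every germ with the same $100$-jet is general in the sense above. Indeed,
the monomials of degree at most four in $z,z^5,z^{25}$ are distinct powers
of $z$ with exponent at most $100$, and $\det\tau'=-25z^8+\cdots$.

Lift this jet to $\CC^4$, and consider the quadruples of binary forms of
degrees $2e,3e,5e,6e$ having that jet at $z=0$. For large $e$, evaluation
at any other point of $\PP^1$ maps these quadruples onto $\CC^4$. The cone
over the boundary has codimension two, so a general quadruple avoids it. We
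obtain a morphism $\PP^1\to{\cal A}_2$ with general period map.

A general point of this curve has automorphism group $\pm1$, and the Brauer
group of $\CC(z)$ vanishes. So the curve is the moduli map of an abelian
scheme ${\cal A}^\circ$ over $\PP^1\setminus S$, for a finite set $S$ with
at least three points. Let $B\to\PP^1$ be a connected finite cover,
unramified outside $S$, that trivializes the $3$-torsion. The moduli space
with level three structure is fine and is finite over ${\cal A}_2$. Hence
the pullback of ${\cal A}^\circ$ extends to an abelian scheme ${\cal A}$
over the compact curve $B$.

Cover $B$ by finitely many coordinate discs, and let $\alpha$ be an
exponent for which proposition~\ref{prop:schottky} holds on all of them.
Put $\nu=8\alpha+2$. Let $X_1\to\PP^1$ be a smooth projective
compactification of ${\cal A}^\circ$. For large $N$ there is a nonzero
section $\theta$ of $K_{X_1}\otimes{\cal O}_{\PP^1}(N)$. It is invariant
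under multiplication by $-1$ in the fibers, and its pullback to ${\cal A}$
is holomorphic.

Now let $P$ be a binary form of degree $2(N+\nu+1)$ with simple zeros, none
in $S$, and let $S'$ be the union of $S$ and these zeros. Twist
${\cal A}^\circ$ by $-1$ along the double cover $w^2=P$. This gives an
abelian scheme over $\PP^1\setminus S'$ that is locally isomorphic to
${\cal A}^\circ$. Let $X_0\to\PP^1$ be a smooth projective compactification
of it, let $Z\subset X_0$ be the closure of the zero section, and let $X$
be the blowup of $X_0$ along $Z$.

The invariant form $\theta$ defines a rational form on $X_0$, and
$\theta^2/P$ is holomorphic there. Away from the zeros of $P$, this holds
because $X_0$ and $X_1$ are bimeromorphic locally over the base. Over a
zero $z=w^2=0$ of $P$, the space $X_0$ is bimeromorphic to the quotient of
a smooth family by $(w,x)\mapsto(-w,-x)$. There $\theta^2/P$ is a
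holomorphic multiple of $(dw\wedge dx_1\wedge dx_2)^2$. This extends to any
resolution, because $\CC^3/\pm1$ has a canonical singularity.

Let $\zeta$ be a nowhere vanishing section of
$K_{\PP^1}\otimes{\cal O}(2)$. By the choice of $\deg P$, for every binary
quadratic form $g$ the tensor
\begin{equation}\label{eq:tensor}
\omega_g=g\,\theta^2\zeta^\nu/P
\end{equation}
is a holomorphic section of $K_{X_0}^2\otimes\operatorname{Sym}^\nu
\Omega^1_{X_0}$. It vanishes over the zeros of $g$.

\subsection{Proof of theorem~\ref{thm:counter}}

Since $Z$ is a section, every fiber of $X_0$, and hence of $X$, has a
reduced component. The blowup of a two-dimensional torus at a point is Oka
(see \cite[section 6.4]{F}, or section 5 below), which gives (i). The
threefold $X_0$ is Oka by theorems~\ref{thm:main} and~\ref{thm:examples},
or by \cite{A2}. A dense entire curve in $X_0$ lifts to one in $X$, which
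gives (ii).

Suppose that $F:\CC^3\to X$ has rank three somewhere. Put $\phi=f\circ F$
and ${\cal D}=\phi^{-1}(S')$, which is nonempty by Picard's theorem. For
$y\notin{\cal D}$ let $\varrho(y)=\dist(y,{\cal D})$. On the ball of radius
$\varrho(y)$ about $y$, the map $F$ induces a map to ${\cal A}$, over a
lift $\phi_B$ of $\phi$ to $B$. Let $J$ be its Jacobian. We measure $J$ and
$d\phi_B$ in fixed smooth metrics on ${\cal A}$ and $B$, and claim that
\begin{equation}\label{eq:jac}
|J(y)|\,|d\phi_B(y)|^{4\alpha}\le C\varrho(y)^{-3-4\alpha}.
\end{equation}

By translating and rescaling we may assume $y=0$ and $\varrho(y)=1$. Since
$\phi$ omits $S$, the Schwarz lemma shows that $\phi_B$ maps a ball of
fixed radius well inside one of our coordinate discs. On this ball the map
to ${\cal A}$ lifts to a pair $(z,x)$ with $x\in\CC^2$. Let $e=|dz(0)|$,
which is bounded and may be assumed nonzero. After a unitary change of
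coordinates, $dz(0)$ is a multiple of $dy_1$. Then $(z,y_2,y_3)$ are
coordinates on a polydisc of radius $ce^2$.

Restrict $x$ to the bidisc $y_3=0$ or $y_2=0$. The set where it meets the
zero section is the preimage of the exceptional divisor of $X$, so it has
no isolated point. Proposition~\ref{prop:schottky} gives
$|\partial x/\partial y_j|\le Ce^{-2\alpha}$ at $0$ for $j=2,3$. Hence
$|J(0)|\le Ce^{1-4\alpha}$, which proves (\ref{eq:jac}).

The hyperbolic metric of $\PP^1\setminus S'$ dominates a multiple of the
Fubini--Study metric divided by $\|P\|^{1/2}$. So the Schwarz lemma also
gives $|d\phi|^2/\|P(\phi)\|\le C\varrho^{-2}$. Choose coordinates with
$\partial\phi/\partial y_1\not\equiv0$, and let $u_g$ be the coefficient of
$(dy_1\wedge dy_2\wedge dy_3)^2\,dy_1^\nu$ in $F^*\omega_g$. For $g\ne0$
this is a nonzero entire function. Since $|d\phi|\le C|d\phi_B|$,
(\ref{eq:tensor}) and (\ref{eq:jac}) give
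$$|u_g|\le C\big(|J|\,|d\phi_B|^{4\alpha}\big)^2\,
\frac{|d\phi|^2}{\|P(\phi)\|}\le C\varrho^{-6-\nu}.$$
For each $s\in S'$ choose $g\neq0$ vanishing at $s$, and let $v$ be the
product of the functions $u_g$ so obtained. Then $v$ is a nonzero entire
function that vanishes on ${\cal D}$. So for some $a>0$,
\begin{equation}\label{eq:v}
|v(y)|\le C\dist(y,\{v=0\})^{-a}.
\end{equation}

This is impossible. For large $R$, choose $y$ maximizing
$(R-|y|)^a|v(y)|$ on the ball of radius $R$. Then $|v|\le2^a|v(y)|$ within
distance $(R-|y|)/2$ of $y$. By Cauchy's estimate, $v$ has no zero within
distance $c(R-|y|)$ of $y$, where $c$ depends only on $a$. By
(\ref{eq:v}), the maximum is therefore bounded independently of $R$.
Letting $R\to\infty$ gives $v\equiv0$. This contradiction proves (iii).
$\BOX$

\section{Further remarks}

One can see directly why the fibers in theorem~\ref{thm:counter} are Oka,
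and why this does not help the total space. For $0\ne k\in\ZZ^4$, the real
hyperplane $k\cdot\beta=0$ contains one complex line $\ell_k$, an
observation that underlies the treatment of tori in \cite{BL1}. If
$k\cdot\beta(x)\notin\ZZ$, then the translates of $\ell_k$ through points
near $x$ miss the origin of the torus. For $x\ne0$ we get two independent
directions in this way, so theorem~\ref{thm:lap} applies to the blowup. But
$\ell_k$ does not depend holomorphically on the fiber.
Proposition~\ref{prop:schottky} shows that no other choice of entire curves
does either.

The open subset $X_0\setminus Z$ of $X$ is not dominable, so removing a
curve from a projective Oka threefold can destroy dominability. Also, $X$
is special in the sense of Campana, because it is birational to a dominable
manifold \cite[section 8]{Cam}. Thus a special projective manifold need not
be Oka, or even dominable.

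Two things are not settled here. The dominating maps given by
theorem~\ref{thm:main} need not preserve fibers, so the simultaneous
uniformization of \cite[theorem 1.2]{BL2} over a hyperbolic base has not
been generalized. And our threefold does contain dense entire curves, so
the implication (d)$\Rightarrow$(c) may survive for arbitrary Oka fibers.
It would follow from a positive answer to this question.

\begin{question}
Let $f:X\to\CC$ be a proper fibration whose general fiber is Oka and whose
every fiber has a reduced component. Does $f$ have a holomorphic section?
\end{question}

\end{document}
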